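\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fG}{\mathcal{G}}
\newcommand{\fT}{\mathcal{T}}
\newcommand{\game}{\mathbb{G}}
\newcommand{\fr}{\mathfrak{F}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\borel}{\mathsf{BOREL}}
\newcommand{\local}{\mathsf{LOCAL}}

\title{Borel Unfriendly Partitions Exist Exactly up to Degree Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A partition of the vertices of a graph is unfriendly if no vertex has more than half of its neighbors in its own part. We study whether every Borel graph of bounded degree has a Borel unfriendly partition into two parts, and we answer this question for every degree bound.
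\begin{enumerate}
\item For every $\Delta\ge5$ there is a hyperfinite $\Delta$-regular Borel forest with no such partition. For large $\Delta$ even three parts are not enough, while four always are. The proof builds on the ID graph version of Marks' games due to Brandt, Chang, Greb\'ik, Grunau, Rozho\v{n} and Vidny\'anszky, and combines it with the Martin--Monk argument from Wadge theory.
\item Every Borel graph of maximum degree at most $4$ has such a partition. More generally, every Borel graph of bounded degree has a Borel $2$-coloring in which each vertex of degree at least three has two neighbors of the other color. Our forests show that two cannot be raised to three, however large the degree.
\end{enumerate}
\end{abstract}

\section{Introduction}

In this work we study a local problem that is solved on finite graphs by any maximum cut. We ask when it can be solved in a Borel way. We begin with what is known about the problem in three areas, and present our results in Section~\ref{sec:contributions}.

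\paragraph{Unfriendly Partitions}
A coloring of the vertices of a graph is \emph{unfriendly} if every vertex has at least as many neighbors of other colors as of its own. An \emph{unfriendly partition} is an unfriendly coloring with two colors. Maximum cuts and compactness show that every locally finite graph has one. The countable case is the subject of the Unfriendly Partition Conjecture, see~\cite{AMP}. Shelah and Milner~\cite{SM} found an uncountable graph with no unfriendly partition, and proved that three colors suffice for every graph.

\paragraph{Descriptive Combinatorics}
Compactness gives no control over the definability of a coloring. The question whether every locally finite Borel graph has a Borel unfriendly partition is attributed to Thomas, see~\cite{CMU,CT}. Conley and Tamuz~\cite{CT} gave a positive answer for bounded-degree graphs of subexponential growth. They also found a solution almost everywhere for probability-measure-preserving graphs of finite average degree. Conley, Marks and Unger~\cite{CMU} found Baire measurable solutions on locally finite forests without leaves, and measurable ones when the forest is also hyperfinite.

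A recent preprint of Pelayo-G\'omez~\cite{PG} gives a locally finite counterexample with unbounded degrees, and partial positive results in degree at most four that leave cubic forests open.\footnote{We describe this preprint from memory. None of our proofs depends on it, and we claim no priority for the cases that it covers.} To our knowledge, the bounded-degree question has remained open for every bound $\Delta\ge3$.

\paragraph{Distributed Computing}
In distributed computing, unfriendly partitions are called locally optimal cuts. Balliu, Hirvonen, Lenzen, Olivetti and Suomela~\cite{BHL} call a coloring \emph{$k$-partial} if each vertex has at least $k$ neighbors of other colors. On regular trees, a $1$-partial $2$-coloring can be found in $O(\log^*n)$ rounds of the $\local$ model. They proved that a $2$-partial $2$-coloring needs $\Omega(\log n)$ deterministic rounds.

Bernshteyn~\cite{Ber} showed that $\local(O(\log^*n))\subseteq\borel$. The inclusion is strict on regular trees~\cite{BCG}, so the distributed lower bound does not decide the Borel question. We will see that the two thresholds are in fact different.

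\section{Our Contributions}\label{sec:contributions}

Our main result settles the bounded-degree question.

\begin{theorem}\label{thm:main}
Every Borel graph of maximum degree at most $4$ has a Borel unfriendly partition. For every $\Delta\ge5$ there is a hyperfinite $\Delta$-regular Borel forest that has none.
\end{theorem}

The two halves follow at once from Theorems~\ref{thm:upper} and~\ref{thm:lower} below. Together these show that, for every $\Delta\ge3$, the $k$-partial $2$-coloring problem on $\Delta$-regular forests is in $\borel$ exactly when $k\le2$.

\subsection{A Copying Version of Marks' Technique}

For each $\Delta\ge3$ we construct a hyperfinite $\Delta$-regular Borel forest $\fG_\Delta$ with the following properties.

\begin{theorem}\label{thm:lower}
In every Borel $2$-coloring of $\fG_\Delta$, some vertex has at most two neighbors of the other color.
\end{theorem}

\begin{theorem}\label{thm:colors}
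Let $q\ge2$. In every Borel $q$-coloring of $\fG_\Delta$, some vertex has at least $2\lfloor\Delta/q\rfloor-6$ neighbors of its own color. In particular, $\fG_{39}$ has no Borel unfriendly $3$-coloring.
\end{theorem}

So the three-color theorem of Shelah and Milner also fails in the Borel setting. Four colors suffice for all bounded-degree Borel graphs, by a known argument (Proposition~\ref{prop:four}). Note that $\fG_\Delta$ has measurable and Baire measurable unfriendly partitions by~\cite{CMU}, so the obstruction is neither one of measure nor one of category.

Through~\cite{Ber}, Theorem~\ref{thm:colors} also rules out $O(\log^*n)$-round $3$-colorings of defect less than $2\lfloor\Delta/3\rfloor-6$. Here the defect is the largest number of neighbors that share a vertex's color. This is within an additive constant of the defect $(2\Delta-4)/3$ achieved in~\cite{BHL}. The round elimination bound of~\cite{BBK} covers defects up to $(\Delta-3)/2$.

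\paragraph{Games on an ID graph}
In Marks' games~\cite{Marks}, two players label a tree. Alice controls one branch at the root and Bob controls the others. Winning strategies are then played against each other to produce a point at which a given Borel coloring fails. Brandt, Chang, Greb\'ik, Grunau, Rozho\v{n} and Vidny\'anszky~\cite{BCG} require the labels to form a homomorphism into an \emph{ID graph}. As the ID graph has no cycles, any combination of strategies produces distinct labels. As it is hard to color, some adjacent labels have the same winners.

This is our starting point. Our ID graph is the graph $\mathbb{G}_0$ of~\cite{KST}. Hyperfinite examples were first obtained from games in~\cite{CJM}, and an ID graph of this kind is used for that purpose in~\cite{Hom}. We let the players write the identifiers bit by bit, as in the Banach--Mazur game, so that no question of measurability arises.

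\paragraph{Copying a color}
It does not help to force fixed colors on the neighbors of the root, because the root can react to them. We need neighbors that \emph{copy} the color of the root, which may not be determined at any finite stage. So in our games Alice also describes a second labeled tree, and Bob must give his root the color of the root of that tree.

If Bob wins in all directions but one, we have the neighbors we want. Otherwise Alice wins in two directions. We then install strategies of Alice in two branches of the tree to be copied, and try again. If this went on forever, her strategies would define a Borel parity function on infinite bit strings, which is impossible. This last step is the argument by which Martin and Monk proved that the Wadge order is well-founded, see~\cite[Theorem~21.15]{Kec}. The two branches given to Alice account for the number two in Theorem~\ref{thm:lower}.

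\subsection{Two Opposite Neighbors}

The loss of two branches is unavoidable.

\begin{theorem}\label{thm:upper}
Every Borel graph of bounded degree has a Borel $2$-coloring in which every vertex $v$ has at least $\min\{2,\lceil\deg(v)/2\rceil\}$ neighbors of the other color.
\end{theorem}

The main case is that of forests. There it is enough to find a Borel coloring with an alternating double ray in each component. We try finitely many random-like colorings, in which each edge is bichromatic with high probability. Where all of them fail, their bichromatic edges can be oriented with out-degree at most one. The average of these orientations then gives enough structure to build double rays directly.

\paragraph{Roadmap}
Section~\ref{sec:prelim} fixes notation and lists the results that we use. Section~\ref{sec:games} proves Theorems~\ref{thm:lower} and~\ref{thm:colors}. Section~\ref{sec:upper} proves Theorem~\ref{thm:upper} and does not depend on Section~\ref{sec:games}.

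\section{Preliminaries}\label{sec:prelim}

\paragraph{Regular trees}
Let $T_\Delta$ be the infinite $\Delta$-regular tree with a root $o$ and a proper edge coloring by $[\Delta]=\{1,\dots,\Delta\}$. We call the edge colors \emph{directions}. The \emph{$\alpha$-branch} at a vertex $v$ consists of the edge of direction $\alpha$ at $v$ and everything beyond it. An edge has \emph{level} $k$ if its endpoint farther from $o$ is at distance $k$ from $o$. For $v\ne o$, the \emph{entry direction} of $v$ is the direction of the last edge on the path from $o$ to $v$. The other $\Delta-1$ branches at $v$ lie \emph{behind} $v$.

\paragraph{Descriptive combinatorics}
A Borel graph is a graph on a standard Borel space whose edge relation is Borel. It is \emph{hyperfinite} if it is an increasing union of Borel subgraphs with finite components. Colorings need not be proper unless we say so. We use the following two theorems.

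\begin{theorem}[Martin~\cite{Martin}]\label{thm:det}
Consider an infinite two-player game of perfect information in which the set of legal moves is always countable and nonempty. If the payoff set is Borel, then one of the players has a winning strategy.
\end{theorem}

\begin{theorem}[Kechris, Solecki, Todor\v{c}evi\'c~\cite{KST}]\label{thm:kst}
A Borel graph of bounded degree has a Borel proper coloring with finitely many colors, and a Borel maximal independent set.
\end{theorem}

Choices from finite sets are always made by a fixed Borel linear order. In a locally finite Borel graph, quantifying over the vertices of a component preserves Borelness, by the Lusin--Novikov theorem~\cite[Theorem~18.10]{Kec}. By K\H{o}nig's lemma, the existence of a ray or a double ray (a two-way infinite path) through a given vertex or edge is then also a Borel condition.

For completeness we recall the two-sweep argument, see~\cite{BEK,BHL}.

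\begin{proposition}\label{prop:four}
Every Borel graph of bounded degree has a Borel unfriendly $4$-coloring.
\end{proposition}
\begin{proof}
Fix a Borel proper coloring $\kappa$ by finitely many integers. In increasing order of $\kappa$, each vertex picks a first bit that differs from the first bits of at least half of its neighbors with smaller $\kappa$. In decreasing order, it picks a second bit in the same way against its neighbors with larger $\kappa$. The pairs of bits form the required coloring.
\end{proof}

\section{A Copying Version of Marks' Technique}\label{sec:games}

Fix $\Delta\ge3$. We first define $\fG_\Delta$ and state a general result about its Borel colorings. We then derive the two lower bounds from it, and finally prove it.

\subsection{The ID graph and the forest}

Bits of binary strings are indexed from $0$, and $p\subseteq p'$ means that $p$ is an initial segment of $p'$. Fix strings $u_n\in\{0,1\}^n$ and directions $\dir(n)\in[\Delta]$, for $n\in\N$, such that
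\begin{equation}\label{eq:dense}
\text{for every finite string $p$ and every $\alpha$ there is $n$ with $p\subseteq u_n$ and $\dir(n)=\alpha$.}
\end{equation}
To do so, assign a separate $n\ge|p|$ to each pair $(p,\alpha)$. The \emph{ID graph} has vertex set $2^\N$. Two sequences are joined by an edge of \emph{index} $n$ if both extend $u_n$ and they differ exactly in bit $n$. The next definition describes the direction-preserving homomorphisms from $T_\Delta$ to this graph.

\begin{definition}[Labeled trees and positions]
A \emph{labeled tree} is a pair $\xi=(z,\ell)$, with $z\in2^\N$ and $\ell\colon E(T_\Delta)\to\N$, that satisfies the following. Let $z_v$ be obtained from $z$ by flipping bit $\ell(e)$ once for each edge $e$ on the path from $o$ to $v$. Then every edge $e=vw$ has direction $\dir(\ell(e))$, and $u_{\ell(e)}\subseteq z_v$ (equivalently, $u_{\ell(e)}\subseteq z_w$).

A \emph{position} $(p,\ell)$ is defined in the same way, except that $p$ is a finite string, $\ell$ is defined on the edges of a finite subtree containing $o$, and all values of $\ell$ are less than $|p|$.
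\end{definition}

Appending bits to $p$ gives another position, and appends the same bits to every $p_v$. A position can always be extended along an unlabeled edge $e$ at a vertex $v$ of its subtree. Indeed, apply~\eqref{eq:dense} to $p_v$ and the direction of $e$ to get $n$, append bits until $p_v$ properly extends $u_n$, and put $\ell(e)=n$. We call this a \emph{fresh} label. It is at least the length that $p$ had before this step.

\begin{lemma}\label{lem:injective}
In a labeled tree the sequences $z_v$ are pairwise distinct. The same holds for the strings $p_v$ in a position.
\end{lemma}
\begin{proof}
Otherwise take a shortest nontrivial path whose ends carry the same string. The largest index $n$ on it occurs an even number of times. Consider the subpath strictly between two consecutive occurrences. It is nontrivial, since adjacent edges have different directions and hence different indices. Only bits below $n$ are flipped along it, and the strings at both of its ends extend $u_n$. These strings are therefore equal, contrary to minimality.
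\end{proof}

The set $X$ of labeled trees is closed in $2^\N\times\N^{E(T_\Delta)}$. For $\xi\in X$, let $\xi^v$ be $\xi$ as seen from $v$: its root carries $z_v$, and its labels are transported by the direction-preserving automorphism that takes $v$ to $o$. The Borel graph $\fG_\Delta$ on $X$ joins $\xi$ to $\xi^v$ for each neighbor $v$ of $o$.

By Lemma~\ref{lem:injective}, the map $v\mapsto\xi^v$ is an isomorphism from $T_\Delta$ onto the component of $\xi$. By the same lemma, the edges of index less than $n$ form components with at most $2^n$ vertices. So $\fG_\Delta$ is a hyperfinite $\Delta$-regular forest.

\begin{theorem}[Copying]\label{thm:copy}
Let $f\colon X\to[q]$ be Borel. Let $P_1,\dots,P_m$ be two-element subsets of $[q]$, and let $I_1,\dots,I_m\subseteq[\Delta]$ be nonempty and pairwise disjoint. Then there are sets $D_i\subseteq I_i$ with $|D_i|\le2$, and directions $\gamma_i\in I_i$, with the following property.

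Let $W$ be a finite set of vertices of $T_\Delta$ other than $o$, such that
\begin{enumerate}
\item[(a)] no vertex of $W$ lies behind another one, or in an $\alpha$-branch at $o$ with $\alpha\in\bigcup_iD_i$;
\item[(b)] each $v\in W$ has its entry direction in $I_{i(v)}\setminus\{\gamma_{i(v)}\}$ for some $i(v)$.
\end{enumerate}
Then there is $\xi\in X$ such that $f(\xi^v)=f(\xi)$ for every $v\in W$ with $f(\xi)\in P_{i(v)}$.
\end{theorem}

\subsection{Applications to unfriendly colorings}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that under a Borel $2$-coloring $f$ every vertex has at most $\Delta-3$ neighbors of its own color. Apply Theorem~\ref{thm:copy} with $m=1$, $P_1=[2]$ and $I_1=[\Delta]$ to get $D$ and $\gamma$. Put into $W$ the neighbors of $o$ in the directions outside $D\cup\{\gamma\}$. If $\gamma\notin D$, add every vertex reached from $o$ by a sequence of directions $\gamma,\beta,\delta$ with $\beta\ne\gamma$ and $\delta\notin\{\beta,\gamma\}$. We obtain $\xi$ such that, in the coloring $v\mapsto f(\xi^v)$, all of $W$ has the color of $o$. Say that this color is $1$.

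Suppose that $\gamma\notin D$, and let $v$ be the $\gamma$-neighbor of $o$. Each neighbor $w\ne o$ of $v$ has $\Delta-2$ neighbors in $W$, so it has color $2$. Thus $v$ has $\Delta-1$ neighbors of color $2$, so it has color $1$.

Hence, whether or not $\gamma\in D$, all neighbors of $o$ in directions outside $D$ have color $1$. There are at least $\Delta-2$ of them, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:colors}]
We may assume $\Delta\ge q$. Take $m=q$, the pairs $P_i=\{i,i+1\}$ modulo $q$, and disjoint sets $I_i$ of size $\lfloor\Delta/q\rfloor$. Let $W$ consist of the neighbors of $o$ in the directions from $\bigcup_i\bigl(I_i\setminus(D_i\cup\{\gamma_i\})\bigr)$. The color of the resulting $\xi$ lies in $P_i$ for two values of $i$. Each of them contributes at least $\lfloor\Delta/q\rfloor-3$ neighbors of that color. For $q=3$ and $\Delta=39$ this gives $20$ of the $39$ neighbors.
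\end{proof}

\subsection{The games}

Fix a Borel map $f\colon X\to[q]$. A \emph{task} is a Borel function $S$ from a Borel subset of $\N^\N$ to $[q]$. We write elements of $\N^\N$ as $x=(x_1,x_2,\dots)$.

\begin{definition}[The game $\game(s,\alpha,S)$]
The game starts from the position with string $s$ and no labeled edges. In round $k=1,2,\dots$ the players move as follows.
\begin{enumerate}
\item Alice appends finitely many bits to the string, labels the edges of level $k$ in the $\alpha$-branch at $o$, and announces a number $x_k\in\N$.
\item Bob appends finitely many bits and labels the other edges of level $k$.
\end{enumerate}
A player may append no bits, but every move must lead to a position. A play produces $\xi\in X$ and $x\in\N^\N$. Alice wins if $x\in\dom S$ and $f(\xi)\ne S(x)$. Otherwise Bob wins.
\end{definition}

Legal moves always exist, since fresh labels can be used. By Lemma~\ref{lem:injective}, a position with string $p$ has at most $2^{|p|}$ vertices, so the length of the string tends to infinity. Thus $\xi$ is well defined, and it depends continuously on the play. By Theorem~\ref{thm:det} the game is determined.

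If Bob wins $\game(s,\alpha,S)$, then he wins $\game(t,\alpha,S)$ for every $t\supseteq s$, because he can regard the extra bits as part of Alice's first move. We say that $\alpha$ \emph{resists $S$ beyond $s$} if Alice wins $\game(t,\alpha,S)$ for every $t\supseteq s$. This property also passes to extensions of $s$.

\begin{lemma}\label{lem:decide}
For every string $s$ and task $S$ there is $t\supseteq s$ such that, for every direction $\alpha$, either Bob wins $\game(t,\alpha,S)$ or $\alpha$ resists $S$ beyond $t$.
\end{lemma}
\begin{proof}
Treat the directions one at a time. If Bob wins the game for $\alpha$ at some extension of the current string, pass to that extension. Otherwise, by determinacy, $\alpha$ resists $S$ beyond the current string. Later extensions preserve both outcomes.
\end{proof}

\paragraph{Several strategies on one tree}
We will let several strategies build one labeled tree. Each is attached to a vertex $v$, which it regards as the root, so the string it sees is $p_v$. Different strategies label disjoint sets of edges.

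Whenever we ask a strategy for a move, we first report the preceding move of its opponent. The report consists of the labels that this move has to provide, together with all bits of $p_v$ that the strategy has not yet seen. For a strategy of Bob we also supply the number $x_k$. We then copy the answer into the common position.

The conditions on a position concern single edges and survive appending bits. So all reports and answers are legal, provided that three conditions hold.
\begin{enumerate}
\item[(i)] The labels to be reported have already been chosen.
\item[(ii)] When a strategy of Alice opens, $p_v$ is the starting string of its game.
\item[(iii)] When a strategy of Bob first moves, $p_v$ extends the starting string of its game.
\end{enumerate}

\begin{definition}[Frame]
A \emph{frame} $\fr$ consists of a starting string $s$ and a list of at most two strategies of Alice, in games with distinct directions. The first of these games starts at $s$. The second starts at the string produced by the opening move of the first strategy. We write $\fr^+$ for the string after all opening moves, so $\fr^+=s$ if the list is empty.

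A \emph{run} of $\fr$ starts from $s$, with the strategies attached to $o$. In round $k$ the strategies make their $k$-th moves in order. Then a \emph{free move} appends finitely many bits and labels the remaining edges of level $k$, in any legal way.
\end{definition}

At each stage of a run, fix an enumeration by $\N$ of the available free moves. Then each $y\in\N^\N$ codes a run, and every run has a code. The resulting labeled tree $\xi_\fr(y)$ is continuous in $y$. For a pair of colors $P$, the \emph{task of $\fr$ for $P$} is
\[
S_{\fr,P}(y)=f(\xi_\fr(y)),\qquad \dom S_{\fr,P}=\{y: f(\xi_\fr(y))\in P\}.
\]

A map $\theta\colon\N^\N\to\N^\N$ is a \emph{contraction} if, for each $k\ge1$, the first $k$ entries of $\theta(y)$ depend only on the first $k-1$ entries of $y$. In a run, the strategies move before the free move. So the map sending $y$ to the sequence announced by either strategy is a contraction.

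The next proposition is the heart of the proof.

\begin{proposition}\label{prop:frame}
Let $P$ be a pair of colors, $I$ a nonempty set of directions, and $s$ a string. There are a frame $\fr$ with directions in $I$ and starting string extending $s$, a string $t\supseteq\fr^+$, and $\gamma\in I$, such that Bob wins $\game(t,\beta,S_{\fr,P})$ for every $\beta\in I\setminus\{\gamma\}$.
\end{proposition}
\begin{proof}
Suppose not. We construct frames $\fr_n$ with tasks $S_n=S_{\fr_n,P}$, and strings $s\subseteq t_0\subseteq t_1\subseteq\cdots$. Let $\fr_0$ start at $s$ and have no strategies.

Given $\fr_n$, apply Lemma~\ref{lem:decide} to $\fr_n^+$ and $S_n$ to get $t_n$. By our assumption, at least two directions in $I$ resist $S_n$ beyond $t_n$. Let $\fr_{n+1}$ start at $t_n$. Its first strategy is a winning strategy of Alice in $\game(t_n,\alpha,S_n)$, for one such direction $\alpha$.

If $n\ge1$, we add a second strategy. Two directions in $I$ resist $S_{n-1}$ beyond $t_{n-1}$, so one of them, $\alpha'$, differs from $\alpha$. Let $t'\supseteq t_{n-1}$ be the string after the opening move of the first strategy. The second strategy is a winning strategy of Alice in $\game(t',\alpha',S_{n-1})$.

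The announcements of the first strategy of $\fr_{n+1}$ define a contraction $\theta_n$. Those of the second strategy of $\fr_{n+2}$ define a contraction $\theta'_n$. Since these strategies win, both maps send all of $\N^\N$ into $\dom S_n$. Identifying $P$ with $\Z_2$, we also have
\begin{align*}
S_n(\theta_n(y))&=S_{n+1}(y)+1 &&\text{for } y\in\dom S_{n+1},\\
S_n(\theta'_n(y))&=S_{n+2}(y)+1 &&\text{for } y\in\dom S_{n+2}.
\end{align*}
Put $\varphi_j^0=\theta_{2j}\circ\theta_{2j+1}$ and $\varphi_j^1=\theta'_{2j}$. These are contractions with values in $\dom S_{2j}$, and
\begin{equation}\label{eq:flip}
S_{2j}(\varphi_j^a(y))=S_{2j+2}(y)+a\qquad\text{for } a\in\Z_2,\ y\in\dom S_{2j+2}.
\end{equation}

For each $b\in2^\N$ there is a unique sequence $x^0(b),x^1(b),\dots$ in $\N^\N$ with
\[
x^j(b)=\varphi_j^{b_j}(x^{j+1}(b))\qquad\text{for all } j.
\]
Indeed, by induction on $k$, these equations define the first $k$ entries of all the $x^j(b)$ simultaneously. The first $k$ entries of $x^j(b)$ depend only on $b_j,\dots,b_{j+k-1}$. In particular, $x^j$ is continuous and does not depend on $b_0,\dots,b_{j-1}$.

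Each $x^j(b)$ is a value of $\varphi_j^{b_j}$, so it lies in $\dom S_{2j}$. Hence $F(b)=S_0(x^0(b))$ is a Borel function on $2^\N$. By~\eqref{eq:flip},
\[
F(b)=b_0+\dots+b_{j-1}+S_{2j}(x^j(b))\qquad\text{for all } j.
\]
So flipping any single bit of $b$ changes $F(b)$. On the other hand, by the Baire property, $F$ is constant on a relatively comeager subset of some cylinder. Flipping a bit that the cylinder does not fix is a homeomorphism of the cylinder, so this subset meets its image. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:copy}}

\begin{proof}
Let $t_0$ be the empty string. For $i=1,\dots,m$, apply Proposition~\ref{prop:frame} to $P_i$, $I_i$ and $t_{i-1}$, obtaining $\fr_i$, $t_i$ and $\gamma_i$. Let $D_i$ be the set of directions of $\fr_i$, and write $S_i=S_{\fr_i,P_i}$.

Now let $W$ be given. Attach the strategies of all frames to $o$. To each $v\in W$, with entry direction $\beta$ and with $i=i(v)$, attach a winning strategy of Bob in $\game(t_i,\beta,S_i)$. It exists by (b), and it labels the edges behind $v$. By (a) and the disjointness of the sets $D_i$, no edge belongs to two strategies.

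We start from the empty string. In round $k$ we label the edges of level $k$ in three steps.
\begin{enumerate}
\item The frames take turns in the order $\fr_1,\dots,\fr_m$. In the turn of a frame, its strategies make their $k$-th moves. In round $1$ only, we extend the string to the starting string of $\fr_i$ just before its turn, and from $\fr_i^+$ to $t_i$ just after it.
\item For each $v\in W$ at distance $d<k$ from $o$, in a fixed order, the strategy at $v$ makes its move number $k-d$.
\item All remaining edges of level $k$ receive fresh labels.
\end{enumerate}

From the point of view of $\fr_i$, this process is a run. Its $k$-th free move consists of the labels of level $k$ outside its own branches, and of the bits appended between its turns in rounds $k$ and $k+1$. Let $y^i$ be the code of this run. The entry $y^i_k$ is known after Step 1 of round $k+1$. To the strategy at $v\in W$ we report $y^{i(v)}_j$ as Alice's $j$-th announcement. This number is needed in Step 2 of round $d+j\ge j+1$, so it is available.

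We check conditions (i)--(iii). In round $k$, a strategy of Alice needs only labels of level less than $k$. Before its $j$-th move, the strategy at $v$ needs the labels within distance $j$ of $v$ in the branch towards $o$. These have level at most $d+j-1$, so they were chosen in earlier rounds. This gives (i). Condition (ii) holds by Step 1. For (iii), the edges between $o$ and $v$ are labeled in Step 3, when the string already extends $t_m$. Their labels are therefore at least $|t_m|$, and $p_v\supseteq t_m\supseteq t_{i(v)}$.

Let $\xi$ be the resulting labeled tree, so that $\xi=\xi_{\fr_i}(y^i)$ for every $i$. Take $v\in W$, put $i=i(v)$, and suppose $f(\xi)\in P_i$. Then $y^i\in\dom S_i$. The play at $v$ has produced $\xi^v$ and $y^i$, and Bob has won it. Hence $f(\xi^v)=S_i(y^i)=f(\xi)$.
\end{proof}

\section{Two Opposite Neighbors in $\borel$}\label{sec:upper}

Let $\fG$ be a Borel graph of bounded degree, and put $r(v)=\min\{2,\lceil\deg(v)/2\rceil\}$. In this section the colors are the elements of $\Z_2$. A partial coloring is \emph{stable} if every colored vertex $v$ has at least $r(v)$ neighbors that have the other color. Coloring more vertices cannot destroy this condition at $v$. We are looking for a stable Borel coloring of all vertices.

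We first show that it suffices to color something in each component. We then show how to do that.

\subsection{Extending partial colorings}

\begin{proposition}\label{prop:extend}
Every stable Borel partial coloring has a stable Borel extension whose uncolored vertices form a union of components of $\fG$, each with minimum degree at least $3$ and no even cycle.
\end{proposition}
\begin{proof}
A \emph{patch} is a coloring of a nonempty finite connected set of vertices. It is \emph{admissible} for a stable partial coloring if its vertices are uncolored and adding it preserves stability.

On patches of a fixed size, having intersecting domains defines a Borel graph of bounded degree. So, by Theorem~\ref{thm:kst}, the patches split into countably many Borel classes, each with pairwise disjoint domains. Go through the classes, visiting each infinitely often. At each visit, add all admissible patches of the class.

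The union of these colorings is Borel and stable. It has no admissible patch. Such a patch would rely on only finitely many colored neighbors, so it would be admissible at all late stages and would have been added.

Let $C$ be a component of the graph induced by the uncolored vertices. It has no even cycle, since an alternately colored even cycle is an admissible patch. Call $v\in C$ \emph{cheap} if $\deg(v)\le2$ or $v$ has a colored neighbor. For a cheap vertex we can fix a \emph{preferred color}, with which it needs at most one more neighbor of the other color.

We claim that $C$ has at most two cheap vertices. Otherwise take a finite subtree of $C$ containing three of them. In one of its two proper $2$-colorings, two of the three get their preferred colors. The path between these two is then an admissible patch, a contradiction.

Suppose that $C$ has a cheap vertex. Then we can select one in a Borel way, and enumerate $C$ by breadth-first search from it. For any finite $C_0\subseteq C$, give color $0$ to $C\setminus C_0$, and color $C_0$ so as to maximize the number of bichromatic edges that meet $C_0$. Every $v\in C_0$ then has at least $\lceil\deg(v)/2\rceil\ge r(v)$ neighbors of the other color. By compactness, the set of stable extensions to all of $C$ is nonempty, and it is closed. Take its lexicographically least element. This is Borel, because a finite assignment extends to a solution exactly when, for each $n$, it extends to one that satisfies the first $n$ vertices.

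Do this on all such $C$ at once. The remaining $C$ have no cheap vertex, so they are components of $\fG$ of minimum degree at least $3$.
\end{proof}

\subsection{Finding alternating double rays}

We will need to suppress vertices of degree two, so we allow edges to carry a parity. Let $\fT$ be a Borel forest of bounded degree, and let $\sigma\colon E(\fT)\to\Z_2$ be Borel. An edge $uv$ is \emph{good} for a coloring $c$ if $c(u)+c(v)=\sigma(uv)$. A path is good if all its edges are.

\begin{proposition}\label{prop:rays}
If $\fT$ has minimum degree at least $3$, then there is a Borel coloring with a good double ray in every component.
\end{proposition}

A \emph{pointer map} is a Borel partial function $\pi$ that sends vertices to neighbors, such that no two vertices point to each other. Its \emph{edges} are the edges $v\pi(v)$. By a \emph{random coloring} we mean a probability distribution on finitely many Borel colorings.

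\begin{lemma}\label{lem:random}
For every pointer map $\pi$ and every $\varepsilon\in(0,1)$ there is a random coloring in which each edge of $\pi$ is good with probability at least $1-\varepsilon$, and each other edge is good with probability $1/2$.
\end{lemma}
\begin{proof}
Choose $L$ with $(1-\varepsilon/2)^L\le\varepsilon/2$. By Theorem~\ref{thm:kst}, there is a Borel map $\kappa$ with finite range that separates any two vertices at distance at most $2L+1$. Mark each value of $\kappa$ with probability $\varepsilon/2$, and give it a uniformly random bit, all independently. A vertex $v$ inherits the mark and the bit of $\kappa(v)$.

From $v$, follow $\pi$ until the current vertex is marked, or is outside $\dom\pi$, or $L$ steps have been taken. This walk is a path, possibly trivial. Let $\rho(v)$ be its last vertex. Define $c(v)$ to be the bit of $\rho(v)$ plus the sum of $\sigma$ along the walk.

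An edge $v\pi(v)$ is good if $\rho(v)=\rho(\pi(v))$. This equality can fail only if $v$ is marked, or if $\pi(v),\dots,\pi^L(v)$ all exist and are unmarked. Each of these events has probability at most $\varepsilon/2$.

For any other edge $uv$, neither walk crosses $uv$. As $\fT$ is a forest, $\rho(u)$ and $\rho(v)$ are distinct, and they are at distance at most $2L+1$. Given the marks, their bits are independent. So $uv$ is good with probability $1/2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rays}]
We will consider finitely many Borel colorings. Whenever one of them has a good double ray in a component, we use it on that component and delete the component from $\fT$. Each deletion removes a Borel set. So on what remains, none of the colorings considered has a good double ray.

For such a coloring, the good edges form trees that are finite or one-ended. Orient each finite tree towards its least vertex and each infinite tree towards its end. This gives a pointer map whose edges are exactly the good edges.

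\paragraph{Averaging}
Start from a constant coloring and repeat the following step four times, with $\varepsilon=1/100$. Sample from the current random coloring, form the pointer map of the sample, and apply Lemma~\ref{lem:random} to it. If an edge fails to be good with probability $\eta$ before a step, then it fails with probability at most $\eta/2+\varepsilon$ after it. After four steps, this probability is at most $1/16+2\varepsilon<1/12$.

Let $\pi$ be the pointer map of the final random coloring. For adjacent $v,u$, put $w(v,u)=\Pr[\pi(v)=u]$. The function $w$ is Borel, and
\[
\sum_{u}w(v,u)\le1,\qquad \frac{11}{12}<w(v,u)+w(u,v)\le1.
\]
Call $u$ a \emph{child} of $v$ if $w(u,v)>1/2$. Each vertex is a child of at most one vertex, and no two vertices are children of each other. If $w(v,u)\le5/12$, then $u$ is a child of $v$.

Since $\deg(v)\ge3$, we can choose a neighbor $g(v)$ with $w(v,g(v))\le1/3$. It is a child of $v$, and $w(g(v),v)>7/12$. Therefore every neighbor $u\ne v$ of $g(v)$ has $w(g(v),u)<5/12$, and so is a child of $g(v)$. There are at least two such neighbors. So we can choose a child $h(v)$ of $g(v)$ other than $g(g(v))$.

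\paragraph{Building the double rays}
As parents are unique, the Borel maps $g$ and $h$ are injective, and $h$ takes values in the complement $Q$ of the range of $g$. In particular, $Q$ meets every component. Also $h(v)\ne v$, since $v$ is not a child of $g(v)$. The sequences
\[
R_s=(s,g(s),g^2(s),\dots),\qquad s\in Q,
\]
are pairwise disjoint rays.

Let $Q'$ be a Borel maximal independent set in the graph on $Q$ with edges $\{s,h(s)\}$, which has maximum degree at most $2$. Then $Q'$ meets every component of $\fT$. For $s\in Q'$, the edge between $g(s)$ and $h(s)$ joins $R_s\setminus\{s\}$ and $R_{h(s)}$ into a double ray. These double rays are pairwise disjoint, since the vertices $s$ and $h(s)$, for $s\in Q'$, are all distinct.

On each of them, give $g(s)$ color $0$ and continue in both directions so that all its edges are good. Give all other vertices color $0$. This coloring is Borel, and it has a good double ray in every remaining component.
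\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

\begin{proof}
Apply Proposition~\ref{prop:extend} to the empty coloring. It remains to color a Borel union of components with minimum degree at least $3$ and no even cycle. We assume that this is all of $\fG$.

Distinct cycles of $\fG$ are edge-disjoint. Otherwise some two vertices would be joined by three internally disjoint paths, and two of these would form an even cycle. Delete the least edge of each cycle. The result is a Borel forest $\fT_0$ with the same components as $\fG$. Each vertex keeps at least half of its edges, so $\fT_0$ has minimum degree at least $2$.

We claim that in $\fT_0$ each vertex $v$ of degree $2$ has a neighbor of degree at least $3$. Such a $v$ has lost an edge of some cycle $Z$. Its other neighbor $u$ on $Z$ keeps both of its edges in $Z$. In $\fG$, the vertex $u$ has a further edge $e$. Either $e$ is kept, or $e$ was deleted from another cycle, in which case the second edge of that cycle at $u$ is kept. This proves the claim.

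So a path of vertices of degree $2$ in $\fT_0$ has at most two vertices. Suppress the vertices of degree $2$. We obtain a Borel forest $\fT$ of bounded degree and minimum degree at least $3$, which meets every component of $\fG$. For an edge $e$ of $\fT$, let $\sigma(e)$ be the length modulo $2$ of the path of $\fT_0$ that $e$ represents.

Take the coloring from Proposition~\ref{prop:rays}, and restrict it to the union of all good double rays. For each edge $e$ in this union, color the path represented by $e$ alternately. This agrees with the colors of both ends, because $e$ is good. We get a Borel partial coloring of $\fG$ in which every colored vertex has at least two neighbors of the other color. It is stable, and it meets every component. Proposition~\ref{prop:extend} therefore extends it to a stable Borel coloring of all of $\fG$.
\end{proof}

\section{Concluding Remarks}

Our arguments leave the following questions open.

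\begin{enumerate}
\item What is the least $\Delta$ such that some Borel graph of maximum degree $\Delta$ has no Borel unfriendly $3$-coloring? We have not tried to optimize the bound $39$.
\item What is the least defect of a Borel $q$-coloring for large $\Delta$? Theorem~\ref{thm:colors}, with the upper bounds discussed above, gives $2\Delta/q-O(1)$ for $q\in\{2,3,4\}$. In our proof each neighbor copies only two colors, and we do not know whether this is optimal for $q\ge5$.
\item Does every Borel graph of bounded degree have a Baire measurable unfriendly partition? Does it have a measurable one for every Borel probability measure? Our forests have both.
\end{enumerate}

\end{document}
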